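\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{mainTheorem}{Theorem}
\renewcommand{\themainTheorem}{\Alph{mainTheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\id}{\mathrm{id}}

\title[Structurally stable foliations]{Structurally stable codimension one foliations on spheres and other closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed orientable manifold of dimension at least five with zero Euler characteristic carries a smooth codimension one foliation that is $C^1$ structurally stable. In particular, every odd-dimensional sphere of dimension at least five has such a foliation, although the three-sphere has none. The holonomy is an explicit pseudogroup, generated by M\"obius maps and two maps with a flat point, that is determined by finitely many relations. We also obtain a $C^1$ structurally stable group of smooth circle diffeomorphisms that contains elements with arbitrarily small support.
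\end{abstract}

\maketitle

\section{Introduction}

Every closed manifold carries structurally stable flows and diffeomorphisms. For foliations of codimension one, existence and stability have had different histories. Thurston \cite{Th76} showed that a closed connected manifold has a smooth codimension one foliation exactly when its Euler characteristic vanishes. Meigniez \cite{Me} showed that, in dimension at least four, all leaves can be made dense. Both constructions involve free choices of interval diffeomorphisms, and they say nothing about stability.

The classical stable foliations live on special manifolds. They include fibrations over the circle whose fiber has no first real cohomology \cite{Th74,LR}, and the weak foliations of algebraic Anosov flows in dimension three \cite{GS80,Gh}. In the other direction, Rosenberg and Roussarie \cite{RR} showed that no foliation of $\Sph^3$ is stable. Every foliation of $\Sph^3$ has a Reeb component \cite{No}, which is a three-dimensional phenomenon. There is, however, an apparent obstruction in all dimensions. By a theorem of Haefliger \cite{Ha}, a smooth codimension one foliation of a closed simply connected manifold has a non-trivial holonomy germ that is the identity on one side. Such a germ is infinitely tangent to the identity, and a single diffeomorphism with such a fixed point is never stable. This raises the question:
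\begin{center}
\textit{Which manifolds, and which spheres, have a stable foliation of codimension one?}
\end{center}
We answer it for orientable manifolds of dimension at least five.

\subsection{Structurally stable foliations}

A smooth foliation $\F$ of a closed manifold $M$ is \textbf{$C^1$ structurally stable} if the following holds for every $\varepsilon>0$. Any foliation whose tangent bundle is of class $C^1$ and sufficiently $C^1$-close to $T\F$ is mapped onto $\F$ by a homeomorphism of $M$ that is $\varepsilon$-close to the identity. A foliation is \textbf{minimal} if all its leaves are dense.

\begin{mainTheorem}\label{A}
Let $M$ be a closed connected orientable manifold of dimension $n\geq5$ with $\chi(M)=0$. Then $M$ carries a minimal $C^\infty$ foliation of codimension one that is $C^1$ structurally stable.
\end{mainTheorem}

\begin{remark}
The condition $\chi(M)=0$ is necessary. Together with \cite{RR}, Theorem \ref{A} settles the question for spheres: for $n\geq2$, the sphere $\Sph^n$ has a stable codimension one foliation if and only if $n$ is odd and $n\geq5$. We know of no published example on a simply connected manifold.
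\end{remark}

\begin{remark}
The perturbed foliation is only of class $C^1$, so neither distortion estimates nor smooth linearization are available. Apart from the fact that a $C^1$-small perturbation of a linear contraction is a contraction, the dynamical arguments below are topological.
\end{remark}

\begin{remark}
We do not settle the case $n=4$. The proof uses general position in leaves of dimension at least four, and the $s$-cobordism theorem.
\end{remark}

\subsection{Stable groups of circle diffeomorphisms}

The mechanism behind Theorem \ref{A} also gives stable group actions. Known stability and local rigidity theorems cover convex cocompact groups \cite{Su} and solvable Baumslag--Solitar groups \cite{BW,BMNR}. In the standard actions of these groups, no non-trivial element is the identity on an interval. Groups that have many such elements, like Thompson's groups, are known to be rigid up to semiconjugacy \cite{GS87,BMRT}. We obtain an actual conjugacy.

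\begin{mainTheorem}\label{B}
There is a finitely generated group $G$ of $C^\infty$ diffeomorphisms of the circle such that
\begin{enumerate}[label=(\roman*)]
\item every open arc contains the support of a non-trivial element of $G$,
\item every action of $G$ by $C^1$ diffeomorphisms that is $C^1$-close to the given action on the generators is conjugate to it by a homeomorphism close to the identity.
\end{enumerate}
\end{mainTheorem}

\subsection{Description of proofs}

\subsubsection{Step 1}
We first find a one-sided germ that is determined by relations. In the coordinate $Y=4^u$, the translation $u\mapsto u+1$ is a dilation, and it conjugates $Y\mapsto Y+1$ to its fourth power. On the projective $u$-line, the map $Y\mapsto Y+1$ is infinitely tangent to the identity at $u=+\infty$, so it extends smoothly by the identity. This map, its mirror image and five M\"obius maps generate a pseudogroup $\Gamma$. Using translation numbers, we show that any perturbation of the generators that satisfies a certain finite list of relations is conjugate to the original.

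\subsubsection{Step 2}
We construct a minimal foliation of $M$ whose holonomy pseudogroup is $\Gamma$. This step adapts the method of holes due to Thurston \cite{Th76} and Meigniez \cite{Me}. We give the construction in full, because every diffeomorphism that enters it must be taken from $\Gamma$.

\subsubsection{Step 3}
A relation in the holonomy need not survive a perturbation, unless it comes from a homotopy inside the leaves. We impose the required relations by surgery in the leaves along a closed transversal. One surgery adds a loop to the leaves, and a second one kills a word in this loop. The word is chosen so that the two surgeries cancel in $M$, while in the leaves they kill both the new loop and a prescribed finite list of commutators. Commutators are enough, since a map close to the identity that commutes with an overlapping system of contractions is the identity on an interval.

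\subsection{Outline of paper}
Section \ref{S2} contains definitions and the two results that we quote from differential topology. In Section \ref{S3} we define $\Gamma$ and prove that it is rigid. In Section \ref{S4} we study its compactly supported elements. Steps 2 and 3 are carried out in Sections \ref{S5} and \ref{S6}. Theorems \ref{A} and \ref{B} are proved in Section \ref{S7}.

\section{Background and definitions}\label{S2}

All foliations are cooriented and of codimension one. All maps between one-dimensional manifolds preserve orientation.

\subsection{Holonomy and perturbations}

Let $c$ be a path in a leaf of $\F$ with endpoints on given transversals, and let $h_c$ be its holonomy germ. If $\F'$ is $C^1$-close to $\F$, then following the plaques of $\F'$ along $c$ defines a map $h'_c$ on a fixed neighborhood of the starting point. It tends to $h_c$ in the $C^1$ topology as $\F'$ tends to $\F$. The assignment $c\mapsto h'_c$ respects concatenation. It also respects any given leafwise homotopy, once $\F'$ is close enough to $\F$.

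\begin{definition}
A leafwise loop $c$ is \textbf{persistent} if there is a neighborhood of its base point on which $h'_c=\id$ for all $\F'$ sufficiently close to $\F$.
\end{definition}

Loops that are contractible in their leaf are persistent. The conjugate of a persistent loop by a leafwise path is persistent.

\subsection{Families of paths}

Let $J$ be an embedded transversal interval. A \textbf{family} over $V\subset J$ is a continuous family of leafwise paths $c_x$, $x\in V$, where $c_x$ goes from $x$ to a point $h_c(x)\in J$. We compose families in the same order as their holonomy maps. Every leafwise path with endpoints on $J$ extends to a family over a neighborhood of its starting point.

A family $c$ over $J$ is \textbf{null, with support in} an open set $V$, if two conditions hold. First, $c_x$ is constant for $x$ outside a compact subset of $V$. Second, as a family of paths in $M$, it is homotopic to the family of segments of $J$ from $x$ to $h_c(x)$, with endpoints fixed and with compact support in $V$. This homotopy need not be leafwise.

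Products and inverses of null families are null. If $c$ is null with support in an interval $V$, and $w$ is any family over $V$, then $wcw^{-1}$ is null with support in $h_w(V)$. Here we contract the paths $ww^{-1}$ near the ends of $h_w(V)$ and extend by constant paths.

\subsection{Transverse structures and suspensions}

Let $\Gamma$ be a pseudogroup of smooth local diffeomorphisms of $\RP$. A \textbf{$\Gamma$-interval} is an open interval with an atlas of charts to $\RP$ whose transition maps lie in $\Gamma$. For a $\Gamma$-interval $I$, let $\G(I)$ be the group of compactly supported diffeomorphisms of $I$ that locally belong to $\Gamma$. A \textbf{$\Gamma$-foliation} is a foliation given by local submersions to $\RP$ that differ by elements of $\Gamma$. Its open transversal arcs are $\Gamma$-intervals.

Let $X$ be a manifold and $\rho:\pi_1X\to\G(I)$ a homomorphism whose image is supported in a compact set $K$. The suspension of $\rho$ is a $\Gamma$-foliation of $X\times I$ that is horizontal outside $X\times K$. The identification of the suspension with $X\times I$ can be prescribed along boundary components and does not affect any gluing, because the diffeomorphisms of $I$ supported in $K$ form a convex set.

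If $X=\Sph^1$ and the monodromy moves the point $c$, then we may assume that the suspension is transverse to $\Sph^1\times\{c\}$. To see this, tilt one turn of the leaf through $c$ so that it closes up to a transverse section. Then straighten this section by a vertical isotopy, supported in the corresponding component of the set of non-fixed points.

\subsection{Round handles and $s$-cobordisms}

A round handle of index $k$ and dimension $n$ is a copy of $\Sph^1\times D^k\times D^{n-k-1}$, attached along $\Sph^1\times\partial D^k\times D^{n-k-1}$. Asimov \cite{As} proved that a closed connected orientable manifold $M$ of dimension $n\geq4$ with $\chi(M)=0$ can be built from round handles. Equivalently, there is a smooth function $f:M\to\R$ whose critical set is a finite union of circles, each with a neighborhood $\Sph^1\times D^{n-1}$ on which
\begin{equation}\label{round}
f(\theta,v,w)=c+|v|^2-|w|^2 .
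\end{equation}
We also use the $s$-cobordism theorem \cite{Ke}: an $h$-cobordism of dimension at least six with zero Whitehead torsion is diffeomorphic to a product.

\section{A rigid pseudogroup}\label{S3}

Let $u$ be the affine coordinate on $\RP=\R\cup\{\infty\}$. Sets of the form $\{|u|\geq R\}$ or $\{|u|>R\}$ are understood to contain $\infty$. Put $t=\log_49$ and
\[
P(u)=u+1,\quad T(u)=u+t,\quad A(u)=4u,\quad B(u)=9u,\quad S(u)=-1/u .
\]
For $u\in\R$, put $s(u)=\log_4(4^u+1)$ and $\bar s(u)=-s(-u)$. In the coordinate $Y=4^u$ we have
\[
P:Y\mapsto4Y,\qquad T:Y\mapsto9Y,\qquad s:Y\mapsto Y+1,\qquad \bar s:Y^{-1}\mapsto Y^{-1}+1 .
\]
On the arc $\{|u|>1\}$ define
\[
g(u)=\begin{cases}s(u),&1<u<\infty,\\ u,&u=\infty\text{ or }u<-1,\end{cases}
\qquad\qquad \bar g(u)=-g(-u).
\]
In the coordinate $x=1/u$, the map $g$ is $x\mapsto x/(1+x\log_4(1+4^{-1/x}))$ for $x>0$ and the identity for $x\leq0$. So $g$ and $\bar g$ are $C^\infty$.

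From now on, $\Gamma$ is the pseudogroup generated by $P,T,A,B,S,g,\bar g$. The restrictions of $g$ and $\bar g$ to $\{|u|>6\}$ suffice as generators. Indeed, $P^{-k}gP^k$ is $Y\mapsto Y+4^{-k}$ on $(6-k,\infty)$, and its $4^k$-th iterate is $s$. This also shows that $s$ and $\bar s$ belong to $\Gamma$ on all of $\R$. The group $\langle P,A\rangle$ consists of the maps $u\mapsto4^ku+d$ with $d\in\Z[1/2]$, which we call \textbf{dyadic maps}.

For $q\in\Z$, let $g_q$ and $\bar g_q$ be the conjugates of $g$ and $\bar g$ by $P^qS$. Near $q$, the fixed set of $g_q$ is $\{u\geq q\}$, and that of $\bar g_q$ is $\{u\leq q\}$. The map $w=g^{3\cdot4^6}$ sends $6$ to $7$. The following relations hold.
\begin{enumerate}[label=(R\arabic*)]
\item On $\RP$,
\begin{gather*}
AP=P^4A,\quad BP=P^9B,\quad AB=BA,\quad TP=PT,\quad AT=T^4A,\\
ASA=S,\quad BSB=S,\quad S^2=(SP)^3=\id .
\end{gather*}
\item $Pg=g^4P$ and $Tg=g^9T$ on $\{|u|\geq4\}$.
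\item $g=\id$ on $[-10,-3]$.
\item On a fixed small closed interval around $7$, the map $wg_6w^{-1}$ commutes with $\bar g_7$, and $w\bar g_6w^{-1}$ commutes with $g_7$.
\item The mirror images of (R2)--(R4) under $u\mapsto-u$.
\end{enumerate}
Each relation holds on a neighborhood of the compact set on which it is stated.

\begin{theorem}\label{rigid}
Let $P',T',A',B',S'$ be $C^1$ diffeomorphisms of $\RP$, and let $g',\bar g'$ be $C^1$ embeddings of $\{|u|\geq2\}$. Suppose that they are sufficiently $C^1$-close to the generators and satisfy {\rm(R1)--(R5)}. Then there is a homeomorphism $h$ of $\RP$ that conjugates $P',T',A',B',S'$ to $P,T,A,B,S$, and satisfies $hg'h^{-1}=g$ and $h\bar g'h^{-1}=\bar g$ on $\{|u|\geq5\}$. Moreover, $h$ tends to the identity as the perturbation tends to zero.
\end{theorem}

We divide the proof into two lemmas. The first begins with the familiar local rigidity of the affine Baumslag--Solitar action; compare \cite{BW,BMNR}.

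\begin{lemma}\label{mob}
There is a homeomorphism $h$, close to the identity, that conjugates $P',A',B',S'$ to $P,A,B,S$, and conjugates $T'$ to a translation.
\end{lemma}

\begin{proof}
The map $A'$ has exactly two fixed points, a source $o$ near $0$ and a sink $o'$ near $\infty$. Let $I=[o,P'o]$. Since $A'P'o=P'^4o$, the four maps $A'^{-1}P'^j$, $0\leq j\leq3$, are contractions of $I$ whose images tile $I$ in order. So there is a homeomorphism $h:I\to[0,1]$ with $hA'^{-1}P'^j=(h+j)/4$.

We have $A'P'^jI=P'^{4j}I\cup\dots\cup P'^{4j+3}I$ for all $j\in\Z$, and the arcs $A'^k(P'^{-1}I\cup I)$ exhaust $\RP\setminus\{o'\}$. Hence the intervals $P'^jI$ tile $\RP\setminus\{o'\}$. Extend $h$ by $h(P'^jx)=h(x)+j$ and $h(o')=\infty$. Then $h$ conjugates $P',A'$ to $P,A$. It is close to the identity, because it is monotone and $h^{-1}(j/4^k)=A'^{-k}P'^jo$.

Conjugate all the maps by $h$ and keep the notation. The map $B'$ commutes with $A$ and is close to $B$, so it fixes $0$. Then $B'(j/4^k)=B'A^{-k}P^j(0)=9j/4^k$, and $B'=B$.

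The map $T'$ commutes with $P$. So it preserves $\R$ and has a translation number $t'$, with $|T'^j(u)-u-jt'|\leq1$ for all $j$ and $u$. The relation $AT'=T'^4A$ gives $4^kT'(u)=T'^{4^k}(4^ku)$. Dividing by $4^k$ and letting $k\to\infty$, we get $T'(u)=u+t'$.

Finally, $S'$ exchanges $0$ and $\infty$, and $S'(4u)=S'(u)/4$, $S'(9u)=S'(u)/9$. The numbers $4^j9^k$ are dense in $(0,\infty)$, so $uS'(u)$ is constant on each half-line. Since $S'^2=\id$ the two constants agree, and $S'(u)=-c/u$. The map $S'P$ sends $\infty\mapsto0\mapsto-c$ and has order three. Hence $c=1$.
\end{proof}

We continue in the coordinate given by $h$. As $h$ is close to the identity, (R2) now holds on $\{|u|\geq5\}$ and (R3) holds on $[-9,-4]$.

\begin{lemma}\label{flat}
We have $T'=T$, and $g'=\id$ on $(-\infty,-5]$. On $[5,\infty)$ the map $g'$ is $Y\mapsto Y+\kappa$ for some $\kappa>0$.
\end{lemma}

\begin{proof}
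For $u\leq-5$ we have $g'(u)=g'^4(u+1)-1$. By induction, $g'=\id$ on $(-\infty,-4]$. In particular $g'$ fixes $\infty$.

On the positive side we use the coordinate $Y$. Put $Y_0=4^5$ and $\lambda=4^{t'}>1$. For $Y\geq Y_0$,
\begin{equation}\label{two}
4g'(Y)=g'^4(4Y),\qquad \lambda g'(Y)=g'^9(\lambda Y).
\end{equation}
Since $g'$ is close to $g$, we have $g'(Y)>Y$ on $[Y_0,4Y_0]$. If $g'$ fixes $4Y$, then it fixes $Y$. So $g'(Y)>Y$ for all $Y\geq Y_0$, and we can define
\[
N(Y)=\max\{j\geq0:g'^j(Y_0)\leq Y\}.
\]
Then $N(g'Y)=N(Y)+1$. By \eqref{two}, the functions $N(4Y)-4N(Y)$ and $N(\lambda Y)-9N(Y)$ are bounded. It follows that $\nu(Y)=\lim_k4^{-k}N(4^kY)$ exists, is non-decreasing, and satisfies
\[
\nu(4Y)=4\nu(Y),\qquad\nu(\lambda Y)=9\nu(Y),\qquad\nu(g'Y)=\nu(Y)+1 .
\]
The last identity uses $4^kg'(Y)=g'^{4^k}(4^kY)$. The first and last identities show that $\nu>0$.

Extend $\nu$ to $(0,\infty)$ by the first identity. By monotonicity, $4^j\leq\lambda^k$ implies $4^j\leq9^k$, and likewise with the inequalities reversed. So $\lambda=9$. Thus $\nu(aY)=a\nu(Y)$ for a dense set of $a>0$, and $\nu(Y)=Y/\kappa$ for some $\kappa>0$. The last identity now says that $g'(Y)=Y+\kappa$.
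\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Lemma \ref{flat} has a mirror image for $\bar g'$. By symmetry, it remains to show that $\kappa=1$. We already know that $g'_q$ and $\bar g'_q$ have the same fixed sets near $q$ as $g_q$ and $\bar g_q$.

By (R4), the map $w'g'_6w'^{-1}$ preserves the fixed set of $\bar g'_7$ near $7$, so it fixes the boundary point $7$. Its own fixed set near $7$ is $\{u\geq w'(6)\}$. Hence $w'(6)\leq7$. The second relation in (R4) gives $w'(6)\geq7$ in the same way. So $4^6+3\cdot4^6\kappa=4^7$, that is, $\kappa=1$.
\end{proof}

\section{Compactly supported elements}\label{S4}

Let $\pi:L\to\RP$ be the universal cover. It is a $\Gamma$-interval. Let $Z$ be the positive generator of the deck group. We identify $\R$ with one component of $\pi^{-1}(\R)$, and lift $P,T,A,B$ so that they preserve it.

\begin{lemma}\label{push}
Let $I$ be a $\Gamma$-interval. Every orbit of $\G(I)$ is dense in $I$. On any given compact interval, each element of $\G(I)$ agrees with a commutator in $\G(I)$.
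\end{lemma}

\begin{proof}
Let $p<0$ be a dyadic rational close to $0$, and let $b$ be the conjugate of $\bar g_0$ by $u\mapsto u+p$. The commutator of $g_0$ and $b$ is the identity near both ends of $[-1/4,1/4]$. It is non-trivial, since $g_0$ moves the boundary point $p$ of the fixed set of $b$. This gives a non-trivial element of $\G(\R)$.

Conjugating by dyadic maps, we can move any point of $\R$ by an element with arbitrarily small support. Using charts, we see that $\G(V)$ has no global fixed point in $V$, for any open subinterval $V\subset I$. So its orbits accumulate at both ends of $V$. As $V$ is arbitrary, the orbits of $\G(I)$ are dense.

Given $f\in\G(I)$, enlarge the compact interval so that it contains the support of $f$. Choose $k\in\G(I)$ that moves this interval off itself. On the interval, $f\circ kf^{-1}k^{-1}=f$.
\end{proof}

In particular, every relatively compact open subinterval of $L$ embeds, as a $\Gamma$-interval, in every $\Gamma$-interval.

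\begin{lemma}\label{germs}
Every $\Gamma$-germ between points of $L$ is the germ of an element of $\G(L)$.
\end{lemma}

\begin{proof}
Call a germ \emph{inner} if it is the germ of an element of $\G(L)$. Let $D\subset L$ be the half-line consisting of $\R$ and everything to its right. Let $\hat g:D\to D$ be $s$ on $\R$ and the identity elsewhere. Given $x\in D$, choose $b\in\G(D)$ such that $\hat g=\id$ near $b(x)$. Then
\begin{equation}\label{cut}
\hat g=(\hat gb^{-1}\hat g^{-1})\,b\quad\text{near }x ,
\end{equation}
and both factors lie in $\G(L)$. So all germs of $\hat g$ are inner. The same holds for its mirror image.

Next, on $\R$ we have
\[
P=s^{-2}\,(P\bar sP^{-1})^{-2}\,s\,\bar s ,
\]
as one sees from
\[
Y\mapsto\frac{Y}{Y+1}\mapsto\frac{2Y+1}{Y+1}\mapsto4Y+2\mapsto4Y .
\]
So the germs of $P$ at points of $\R$ are inner.

Let $\Lambda$ be the group of all lifts to $L$ of elements of $\langle P,T,A,B,S\rangle$. It normalizes $\G(L)$. For $\sigma\in\Lambda$ and $b\in\G(L)$ we have $\sigma=(\sigma b\sigma^{-1})^{-1}\sigma b$. Hence the open set of points where $\sigma$ has an inner germ is $\G(L)$-invariant, and by Lemma \ref{push} it is empty or all of $L$. The elements for which it is all of $L$ form a normal subgroup $\mathcal N$ of $\Lambda$, and $P\in\mathcal N$.

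The ring $\Z[1/6]$ is Euclidean, so $\mathrm{PSL}(2,\Z[1/6])$ is generated by elementary matrices. These are powers of conjugates of $P$ under $\langle A,B,S\rangle$. Therefore $\mathcal N$ contains lifts of $A$, $B$ and $S$. It then contains $[A,T]=T^3$ and $[B,T]=T^8$, and hence $T$.

Let $Q\in\mathcal N$ be the conjugate of $P$ by a lift of $S$. It fixes $0$ and covers $u\mapsto u/(1-u)$. Then $PQP$ is the lift of $S$ that sends $-1$ to $1$, so its square is $Z$. Thus $\mathcal N=\Lambda$. Every $\Gamma$-germ on $L$ is a product of germs that we have shown to be inner and their inverses.
\end{proof}

We now fix two finite sets of elements. Put $E=[-1,1]$.

\begin{lemma}\label{ab}
For $-3\leq j\leq3$ there are commutators $a_j$ in $\G(L)$ and $b_j$ in $\G((-3,3))$ such that
\[
a_j(u)=\frac u4+\frac{3j}8\ \text{ on }[-4,4],\qquad b_j=a_j\ \text{ on }[-2,2].
\]
\end{lemma}

\begin{proof}
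Take an element of $\G(L)$ whose germ at $0$ is $A^{-1}$. After conjugation by a power of $A$, it equals $u/4$ on $[-10,10]$. Conjugate it by $u\mapsto u+j/2$, and use Lemma \ref{push} to replace it by a commutator $a_j$. To obtain $b_j$, conjugate $a_j$ by an element of $\G(L)$ that is the identity on $[-2,2]$ and moves the supports of both entries of the commutator into $(-3,3)$.
\end{proof}

Each $a_j$ maps $[-2,2]$ and $[-3,3]$ into their interiors, and the intervals $a_j(\operatorname{int}E)$ cover $E$. Consequently:
\begin{equation}\label{cover}
\begin{gathered}
\text{for $x\in E$ and $k\geq1$ there is a word $a$ of length $k$ in the $a_j$}\\
\text{such that $x\in a(\operatorname{int}E)$, and $a([-3,3])$ has length $6\cdot4^{-k}$.}
\end{gathered}
\end{equation}
This covering property is robust. It is the one-dimensional mechanism behind the blenders of Bonatti and D\'iaz \cite{BD}.

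\begin{lemma}\label{blender}
Let $b'_j$ be $C^1$-close to $b_j$, and let $c$ be a continuous map that is $C^0$-close to the identity. If $cb'_j=b'_jc$ on $[-2,2]$ for all $j$, then $c=\id$ on $E$.
\end{lemma}

\begin{proof}
The maps $b'_j$ are contractions of $[-2,2]$, and the sets $b'_j(E)$ cover $E$. So, under the semigroup that they generate, the orbit closure of any point of $[-2,2]$ contains $E$. Let $x_0$ be the fixed point of $b'_0$ in $[-2,2]$. Then $c(x_0)$ is a nearby fixed point of $b'_0$, so $c(x_0)=x_0$. Hence $c$ fixes the orbit of $x_0$, and therefore it fixes $E$ pointwise.
\end{proof}

\section{Foliations with holonomy $\Gamma$}\label{S5}

Let $M$ be as in Theorem \ref{A}. Fix a compact interval $F\subset L$ whose interior contains $[-4,4]$ and an interval $[p,Zp]$.

\begin{theorem}\label{exist}
The manifold $M$ carries a minimal $\Gamma$-foliation with an embedded transversal $J$, identified as a $\Gamma$-interval with a neighborhood of $F$ in $L$, such that
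\begin{enumerate}[label=(\roman*)]
\item every $\Gamma$-germ between points of $F$ is the holonomy of a leafwise path,
\item each $a_j$ is the holonomy of a family over $J$, and each $b_j$ is the holonomy of a null family with support in $(-3,3)$.
\end{enumerate}
\end{theorem}

We will use the following standard fact. If the closure of every leaf of a foliation of a connected manifold has non-empty interior, then the foliation is minimal. Indeed, each leaf then lies in the interior of its own closure, so leaf closures are open.

\subsection{Foliations with holes}

Put $r=n-3\geq2$. A \textbf{holed foliation} is a $\Gamma$-foliation of the complement in $M$ of finitely many disjoint \textbf{cores} $\{0\}\times\Tor^r\times K$. Each core has a neighborhood $D^2\times\Tor^r\times I$, where $K$ is a compact subinterval of the $\Gamma$-interval $I$. In this neighborhood the foliation is horizontal at heights outside $K$. Over $(D^2\setminus0)\times\Tor^r$ it is a suspension, with trivial monodromy along $\Tor^r$ and monodromy $\varphi=[\alpha,\beta]$ around $\partial D^2$, where $\alpha,\beta\in\G(\operatorname{int}K)$.

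Any such $\varphi$ can be \textbf{inserted} in a flow box $D^{n-1}\times I$. To do so, embed $\Tor^r$ in a hyperplane of $D^{n-1}$, let $W$ be the region of the hyperplane that it bounds, cut along $W\times I$, and reglue by $\varphi$. A meridian of $\Tor^r$ then defines a family, over a vertical fiber away from $W$, with holonomy $\varphi$. At heights above and below $K$ the meridian contracts in its leaf. Since the box is contractible, we obtain a null family with support in any given interval neighborhood of $K$.

\begin{lemma}\label{holed}
The manifold $M$ carries a holed foliation.
\end{lemma}

\begin{proof}
Take $f$ as in \eqref{round}, and regard its target $\R$ as a $\Gamma$-interval. Away from the critical circles, $f$ defines a $\Gamma$-foliation. Consider a circle with critical value $c$. Let $I$ be a very short interval around $c$, and choose a commutator $\varphi\in\G(I)$ that moves $c$. Take its suspension on $\Sph^1\times\R$, transverse to $\Sph^1\times\{c\}$. The map $(\theta,f)$ is transverse to this suspension, so the pull-back is a non-singular $\Gamma$-foliation near the circle. It agrees with the old foliation outside $f^{-1}(I)$. If the circle is a local extremum, this modification has compact support and we are done.

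Otherwise $v\in\R^{a+1}$ and $w\in\R^{b+1}$, with $a,b\geq0$ and $a+b=r$. We use the pull-back only where $|v||w|\leq\delta$, for a small $\delta$. The region $\{\delta\leq|v||w|\leq2\delta,\ f\in I\}$ is a product $X\times I$, with $f$ as last coordinate and
\[
X=(\Sph^1\times\Sph^a)\times(\Sph^b\times[\delta,2\delta]).
\]
We need monodromy $\varphi$ along $\Sph^1$ on the inner boundary of $X$, and trivial monodromy on the outer boundary.

For $k\geq1$, the torus $\Tor^k$ embeds in $\R^{k+1}\setminus0\cong\Sph^k\times(0,1)$ so as to separate the two ends. Denote its image by $\Sigma_k$, and let $\Sigma_0=\Sph^0\times\{1/2\}$. Place $\Sigma_a$ in $(\text{arc})\times\Sph^a\subset\Sph^1\times\Sph^a$, and $\Sigma_b$ in $\Sph^b\times(\delta,2\delta)$. Let $R$ be the region between $\Sph^b\times\{\delta\}$ and $\Sigma_b$.

The hypersurface $W=\Sigma_a\times R$ misses the outer boundary of $X$, and its trace on the inner boundary is dual to $[d\theta]$. The rest of $\partial W$ is $\Sigma_a\times\Sigma_b$, a union of $r$-tori. Cutting along $W\times I$ and regluing by $\varphi$ gives the required interpolation, with one core for each of these tori.
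\end{proof}

\begin{lemma}\label{holedmin}
The manifold $M$ carries a minimal holed foliation with a transversal $J$ that satisfies {\rm(i)} and {\rm(ii)}. All the paths needed for {\rm(i)} and {\rm(ii)} are products of paths from finitely many null families and their inverses.
\end{lemma}

\begin{proof}
Start with Lemma \ref{holed}. Moving radially away from the cores, we see that all leaves meet a fixed compact set. So there are finitely many flow boxes $D^{n-1}\times(-4,4)$, whose last coordinate is a $\Gamma$-chart, such that every leaf meets one of them at a height in $E$. In these boxes choose pairwise disjoint thin subboxes of full height, and insert all the $b_j$ in each subbox.

By Lemmas \ref{push} and \ref{germs} and compactness, there are finitely many commutators in $\G(L)$ whose germs include those of $Z$ and of lifts of the generators of $\Gamma$ at all points of a large compact interval. Here $g$ and $\bar g$ are restricted to $\{|u|\geq6\}$. Every $\Gamma$-germ between points of $F$ is a product of these germs and their inverses, since intermediate points can be returned to $F$ by powers of $Z$. Add the $a_j$ and $b_j$ to this finite list. Let $J\supset F$ be a bounded open interval that contains the supports of all entries of the commutators in the list. By the remark after Lemma \ref{push}, there is a further thin flow box with transversal $J$. Insert the whole list in it. This gives (i) and (ii).

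Removing the thin boxes does not disconnect any old leaf, and every new leaf contains what remains of an old leaf. So every new leaf meets one of the original boxes at a height in $E$. The orbit of this height under the $b_j$ is dense in $E$. Hence the closure of each new leaf has interior, and the new foliation is minimal.
\end{proof}

\subsection{Filling the holes}

The next lemma is Meigniez's lemma on bracketed monodromy \cite[Section 2.3]{Me}, stated for $\Gamma$-foliations. The proof is his.

\begin{lemma}\label{bracket}
Let $V$ be a closed manifold and $\mathcal S$ a suspension $\Gamma$-foliation of $V\times I$. Suppose that $\mathcal S$ is transverse to $V\times\{c_1\}$ and $V\times\{c_2\}$, and horizontal on $V\times K$, where $K\subset(c_1,c_2)$ is a finite union of compact intervals. Let $\alpha,\beta\in\G(I)$ be supported in $\operatorname{int}K$. Pull $\mathcal S$ back to $\partial D^2\times V\times I$, and add the monodromy $[\alpha,\beta]$ around $\partial D^2$. The result extends to a $\Gamma$-foliation of $D^2\times V\times I$, horizontal near the ends of $I$, in which every leaf meets $\partial D^2\times V\times I$.
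\end{lemma}

\begin{proof}
Create a cancelling pair of critical points, of indices $1$ and $2$ and with values $c_1$ and $c_2$, in the height function of $D^2\times I$. The resulting function $f$ is unchanged outside a compact subset of the interior. Its level sets are connected, and those between $c_1$ and $c_2$ are tori with one boundary component.

The map $\id_V\times f$ is transverse to $\mathcal S$, because its critical set maps diffeomorphically onto $V\times\{c_1,c_2\}$. Pull back $\mathcal S$ by this map. Now $f^{-1}(K)$ is the product of a one-holed torus with $K$. On $V\times f^{-1}(K)$, replace the horizontal foliation by the suspension that sends the two free generators of the fundamental group of the one-holed torus to $\alpha$ and $\beta$. The boundary monodromy is $[\alpha,\beta]$. Every leaf reaches the boundary within a slice $D^2\times\{v\}\times I$.
\end{proof}

The reduction to this lemma follows the rolling-up procedure of \cite{Th76,Me}.

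\begin{proof}[Proof of Theorem \ref{exist}]
Take the holed foliation of Lemma \ref{holedmin}. By minimality, for each core there is a positive transversal arc from the top to the bottom of the segment $\{0\}\times\{0\}\times K$, vertical near its ends. By general position, these arcs are embedded and disjoint. They also miss $J$ and the finitely many null families of Lemma \ref{holedmin}. All changes below take place in thin neighborhoods of the cores and the arcs, so (i) and (ii) are preserved.

Fix one core, with a thin neighborhood $X\times I$, where $X=D^2\times\Tor^r$. The arc closes up $I$ to a circle $O$ with a $\Gamma$-structure. Since $M$ is orientable, there is a small ball $X_0\subset X$ around $(0,0)$ such that $X_0\times I$ and a tube around the arc together form a product $X_0\times O$. The foliation is horizontal on the tube.

\emph{A chain of tori.} Let $\theta_1,\dots,\theta_r$ be the coordinates on $\Tor^r$. Put $V_0=\{0\}\times\Tor^r$ and $W_0=(\text{radius})\times\Tor^r$. Suppose that $V_j$ and $W_j$ have been defined, and are products with the circles $\theta_{j+1},\dots,\theta_r$. Take a thin tubular neighborhood $D^2\times V_j$ with the same product structure, which meets $W_j$ in $(\text{radius})\times V_j$. Put
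\[
W_{j+1}=D^2\times(V_j\cap\{\theta_{j+1}=0\}),\qquad V_{j+1}=\partial W_{j+1}.
\]
If the successive tubes are thin enough, then $V_0,\dots,V_r$ are disjoint $r$-tori and $V_r\subset X_0$. Let $N_j$ be smaller, pairwise disjoint tubular neighborhoods of the $V_j$, with $N_r\subset X_0$.

Intersection with $W_j$ defines a class $\ell_j\in H^1(X\setminus V_j;\Z)$. With suitable coorientations, these classes have the following properties.
\begin{itemize}
\item On $\partial N_j=\partial D^2\times V_j$, the class $\ell_j$ is $1$ on $\partial D^2$ and $0$ on $V_j$. The other $\ell_k$ extend over $N_j$.
\item For $j<r$, the restriction of $\ell_{j+1}$ to $V_j$ is represented by the fibration $\theta_{j+1}:V_j\to\Sph^1$.
\item The restriction of $\ell_{r-1}$ to $V_r$ is represented by the projection to the factor $\partial D^2$ of $V_r$.
\item On $\partial X$, all $\ell_j$ with $j\geq1$ vanish.
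\end{itemize}

\emph{New monodromy.} Let $\varphi_0$ be the monodromy of the core, and let $K_0=K$. Choose disjoint compact intervals in $I$, in the order
\[
K_r^-<\dots<K_1^-<K_0<K_1^+<\dots<K_r^+,
\]
and put $K_j=K_j^-\cup K_j^+$. By Lemma \ref{push}, for $j\geq1$ there is a commutator $\varphi_j$ of elements supported in $\operatorname{int}K_j$ that moves points $c_j^-\in K_j^-$ and $c_j^+\in K_j^+$. The $\varphi_j$ commute. Over $X\setminus\bigcup_j\operatorname{int}N_j$, take the suspension of $\prod_j\varphi_j^{\ell_j}$. It agrees with the old foliation along $\partial X\times I$.

\emph{Filling.} For $j<r$, apply Lemma \ref{bracket} to $N_j\times I$. We take $V=V_j$, the set $K_j$, the points $c_1=c_{j+1}^-$ and $c_2=c_{j+1}^+$, and the suspension $\mathcal S$ of $\prod_{k\neq j}\varphi_k^{\ell_k}$. At heights in $K_{j+1}$, this suspension is pulled back from a circle by a fibration. So it can be made transverse to $V_j\times\{c_{j+1}^\pm\}$.

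For $j=r$ we work in $N_r\times O$, and cut $O$ at a point between $K_0$ and $K_1^+$. In the resulting interval the order is
\[
\dots<K_{r-1}^+<K_r^+<K_r^-<K_{r-1}^-<\cdots .
\]
So Lemma \ref{bracket} applies to $K_r$, with $c_1=c_{r-1}^+$ and $c_2=c_{r-1}^-$.

Doing this for each core, we obtain a $\Gamma$-foliation of $M$. Every leaf reaches the unchanged part of $M$. The leaves of that part are dense in it, since the thin neighborhoods that we removed do not disconnect leaves. So the foliation is minimal.
\end{proof}

\section{Making loops persistent}\label{S6}

Let $\F$ and $J$ be as in Theorem \ref{exist}. We write $a_j$ and $b_j$ also for the families in (ii). Let $\Pi(\F)$ be the groupoid of leafwise homotopy classes of leafwise paths with endpoints on $J$.

\begin{theorem}\label{surgery}
Let $\mathcal K$ be a finite union of families of loops with trivial holonomy, each defined over a compact subset of $J$. Then there are a minimal $\Gamma$-foliation $\F_1$ of a manifold diffeomorphic to $M$, which also has $J$ as a transversal, and a surjective morphism $\iota:\Pi(\F)\to\Pi(\F_1)$ such that
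\begin{enumerate}[label=(\roman*)]
\item $\iota$ preserves endpoints and holonomy germs, and sends families to families,
\item every loop in $\iota(\mathcal K)$ is persistent for $\F_1$.
\end{enumerate}
\end{theorem}

\subsection{Reduction to one family}

By minimality, each loop in $\mathcal K$ is conjugate to a loop based in $E$. This loop extends to a family of loops with trivial holonomy over a short interval. Conjugating by a long word given by \eqref{cover}, we may assume that the family is defined over $[-3,3]$ and that the base point lies in $\operatorname{int}E$. By compactness, there are finitely many families $c_i$ over $[-3,3]$, with trivial holonomy, such that every loop in $\mathcal K$ is conjugate to some $(c_i)_x$ with $x\in\operatorname{int}E$.

The commutators $[c_i,b_j]$ are null families with trivial holonomy and support in $(-3,3)$. Conjugate them by words in the $a_j$ so that their supports are pairwise disjoint and lie in $(1/4,1/2)$. Let $\rho$ be the product of these conjugates. It is a null family of loops.

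It suffices to construct $\F_1$ and $\iota$ so that (i) holds and $\iota(\rho_x)$ is trivial for all $x$. Indeed, all the loops $[c_i,b_j]_x$ are then contractible in the leaves of $\F_1$. For any nearby foliation, the holonomies of $c_i$ and $b_j$ therefore commute on $[-2,2]$, and Lemma \ref{blender} gives (ii).

We need two more null families. By \eqref{cover}, every point of $E$ is moved by a conjugate of some $b_j$ with arbitrarily small support. So, as in Lemma \ref{push}, the null families supported in an open interval $V\subset E$ can move any point of $V$ arbitrarily close to either end of $V$. Hence there are null families $\chi$ and $\psi$ with
\begin{align}
&\operatorname{supp}\chi\subset(-\tfrac12,\tfrac12),
&&h_\chi([-\tfrac18,\tfrac18])\supset[-\tfrac14,\tfrac14],\label{chi}\\
&\operatorname{supp}\psi\subset(-1,-\tfrac18)\cup(\tfrac18,1),
&&h_\psi([-\tfrac14,\tfrac14])\supset[-\tfrac12,\tfrac12].\label{psi}
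\end{align}

\subsection{Two surgeries}

Let $m=n-1\geq4$ be the dimension of the leaves. By minimality, $E$ is contained in an embedded closed transversal $C$. Extend $\rho,\chi,\psi$ over $C$ by constant paths. Since $M$ is orientable, $C$ has a neighborhood $C\times D^m$ foliated by the discs $\{x\}\times D^m$.

\emph{First surgery.} Remove two small balls from $D^m\setminus0$, and join their boundaries by an orientable tube $\Sph^{m-1}\times[0,1]$. Do this for all $x\in C$ at once. We obtain a manifold $M_0$ with a $\Gamma$-foliation. By general position, the removed sets miss $J$, the families chosen above, and the homotopies which show that $\rho,\chi,\psi$ are null. These homotopies have dimension $3<m$.

Let $\tau_x$ be the loop at $x\in C$ that runs once through the new tube, along the same curve for all $x$. It has trivial holonomy. For a family $\xi$ over $C$, write $\tau^\xi=\xi^{-1}\tau\xi$. Thus $(\tau^\xi)_x$ is a loop at $x$ that is conjugate to $\tau_{h_\xi(x)}$. Define
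\begin{equation}\label{word}
\gamma=\tau\cdot(\tau^{\psi})^{-1}\cdot\tau^{\psi\chi}\cdot\rho .
\end{equation}
This is a family of leafwise loops with trivial holonomy, and we view it as a map $\gamma:C\times\Sph^1\to M_0$.

\begin{lemma}\label{key}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The maps $\gamma,\tau:C\times\Sph^1\to M_0$ are homotopic.
\item In any quotient of the leafwise fundamental groupoid in which all the $\gamma_x$ are trivial, all the $\tau_x$ and $\rho_x$ are trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
The families $\rho,\psi,\psi\chi$ are null, so we can deform them to families of segments in $C$, and then shrink these segments. This deforms $\gamma$ to $\tau\tau^{-1}\tau$, and proves (a).

For $x\in C\setminus(-1/2,1/2)$, the paths $\chi_x$ and $\rho_x$ are constant. The second and third factors of \eqref{word} cancel, so $\gamma_x\simeq\tau_x$. Hence these $\tau_x$ are trivial in the quotient.

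For $x\in[-1/8,1/8]$, the paths $\psi_x$ and $\rho_x$ are constant. Now the first two factors cancel, so $\gamma_x$ is conjugate to $\tau_y$ with $y=h_\psi h_\chi(x)$. By \eqref{chi} and \eqref{psi}, these points $y$ cover $[-1/2,1/2]$.

So all the $\tau_x$ are trivial, and \eqref{word} reduces to $\gamma_x=\rho_x$. This proves (b).
\end{proof}

\emph{Second surgery.} After a small deformation along the leaves, $\gamma$ is a smooth embedding that misses $J$. Indeed, a double point requires $m\geq4$ equations to hold on the $3$-dimensional set of pairs of points with the same local height. Singular points and intersections with $J$ are excluded in the same way.

The leafwise normal bundle of this torus has rank $m-1\geq3$. By Lemma \ref{key}(a) it is stably trivial, since $TM_0$ is trivial along the torus $\tau$. So it is trivial. The torus therefore has a neighborhood $C\times\Sph^1\times D^{m-1}$ in which the foliation is given by the projection to $C$. Replace this neighborhood by $C\times D^2\times\Sph^{m-2}$, foliated in the same way. We obtain a $\Gamma$-foliation $\F_1$ of a manifold $M_1$.

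\begin{proof}[Proof of Theorem \ref{surgery}]
In each leaf, the surgeries are performed along submanifolds of dimension at most one. Since $2+1<m$, leafwise paths and leafwise homotopies can be pushed off them. This defines $\iota$ and gives (i).

Each $\gamma_x$ bounds a disc in its leaf of $\F_1$. By Lemma \ref{key}(b), all the $\tau_x$ and $\rho_x$ are contractible in the leaves of $\F_1$. As explained above, this gives (ii).

Every leafwise path of $\F_1$ with endpoints on $J$ can be pushed off the spheres $\{x\}\times\{0\}\times\Sph^{m-2}$, which have codimension two in the leaves. It is then homotopic to a product of paths of $\F$ and loops $\tau_x^{\pm1}$. So $\iota$ is surjective. Every leaf of $\F_1$ meets $J$ in a dense set, so $\F_1$ is minimal.

It remains to identify $M_1$. Let $W$ be the trace of the two surgeries:
\[
W=M\times[0,1]\ \cup\ (C\times D^1\times D^m)\ \cup\ (C\times D^2\times D^{m-1}).
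\]
Relative to $M$, it has the simple homotopy type of $M\cup(C\times D^1)\cup_\gamma(C\times D^2)$. By Lemma \ref{key}(a) we may replace $\gamma$ by $\tau$. The resulting complex collapses to $M$, as the product of $C$ with an elementary collapse. So $M\subset W$ is a simple homotopy equivalence.

Seen from $M_1$, the cobordism consists of round handles of indices $m-1\geq3$ and $m$. So $\pi_1M_1\to\pi_1W$ is an isomorphism. By duality, $W$ is an $h$-cobordism. It has zero torsion and dimension $n+1\geq6$, so $M_1$ is diffeomorphic to $M$.
\end{proof}

\section{Proof of main theorems}\label{S7}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\F$ and $J$ be as in Theorem \ref{exist}. We choose a set of loops $\mathcal K$, and show that the resulting foliation $\F_1$ is stable.

\emph{Choice of the loops.} By Theorem \ref{exist}(i), there is a family $z$ over a neighborhood of $p$ with holonomy $Z$. Let $J_1\subset F$ be an open interval slightly larger than $[p,Zp]$, so that any two distinct points of $\overline{J_1}$ with the same image under $\pi$ are joined by a path of $z^{\pm1}$.

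For each generator $\sigma$ of $\Gamma$, cover its domain by finitely many small compact arcs with overlapping interiors. For $g$ and $\bar g$ we use the domain $\{|u|\geq2\}$. Over a neighborhood of a lift of each arc, choose a family with endpoints in $J_1$ whose holonomy is a lift of $\sigma$. Call these families and $z$ \emph{basic}. Every $\Gamma$-germ between points of $J_1$ is the holonomy of a product of basic paths and their inverses, in which $g$ and $\bar g$ are used only on $\{|u|>6\}$. We call such a product a \emph{basic word}.

Let $J_2$ be a non-empty open interval with closure in $J_1$. By minimality, $M$ is covered by the interiors of finitely many compact flow boxes $U_i$, each with a continuous choice of leafwise paths $p_i(x)$ from $x\in U_i$ to $J_2$. Every leafwise path with endpoints in $J_2$ is homotopic to a product of the paths
\begin{equation}\label{gen}
p_j(x)p_i(x)^{-1}\quad(x\in U_i\cap U_j),\qquad\qquad p_i(x)\quad(x\in U_i\cap\overline{J_2})
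\end{equation}
and their inverses. By compactness, the paths \eqref{gen} lie, up to homotopy, in finitely many families over compact intervals, each of which has the same holonomy as a family of basic words.

Let $\mathcal K$ consist of the following loops with trivial holonomy:
\begin{enumerate}[label=(\alph*)]
\item the loops that compare two basic families for the same generator on an overlap, with $z^{\pm1}$ inserted where needed,
\item the loops that spell the relations (R1)--(R5) in basic paths,
\item the loops that compare the paths \eqref{gen} with the corresponding basic words.
\end{enumerate}
This is a finite union of families over compact sets. Let $\F_1$ and $\iota$ be given by Theorem \ref{surgery}, and regard paths of $\F$ as paths of $\F_1$ by means of $\iota$. Let $\F'$ be $C^1$-close to $\F_1$.

\emph{Conjugating the holonomy.} Gluing the ends of $J_1$ by $h'_z$ produces a $C^1$ circle, which we identify with $\RP$. This gives a local diffeomorphism $\pi':J_1\to\RP$ that is $C^1$-close to $\pi$ and satisfies $\pi'h'_z=\pi'$.

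Project the perturbed holonomies of the basic families by $\pi'$. Since the loops (a) are persistent, the projections fit together to maps $P',T',A',B',S',g',\bar g'$ that are $C^1$-close to the generators. Since the loops (b) are persistent, these maps satisfy (R1)--(R5). Let $h$ be given by Theorem \ref{rigid}. Write $h\pi'=\pi H$, where $H:J_1\to L$ is increasing and close to the inclusion.

Call a leafwise path $c$ of $\F_1$ with endpoints in $J_1$ \emph{good} if
\[
H\circ h'_c=h_c\circ H
\]
on a fixed neighborhood of its starting point, for all $\F'$ close enough to $\F_1$. Products and inverses of good paths are good, and persistent loops are good. Basic words are good by Theorem \ref{rigid}. Since the loops (c) are persistent, the paths \eqref{gen} are good. As $\iota$ is surjective, every leafwise path of $\F_1$ with endpoints in $J_2$ is good.

\emph{The homeomorphism.} Cover $M_1$ by the interiors of finitely many compact flow boxes $U_i$ of $\F_1$, with paths to $J_2$ as before. These paths define submersions $q_i$ from neighborhoods of $U_i$ to $J_2$, constant on the plaques of $\F_1$. Following $\F'$ along the same paths gives submersions $q'_i$ that are $C^1$-close to $q_i$ and constant on the plaques of $\F'$.

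Fix a flow positively transverse to $\F_1$. For $x\in U_i$, let $\Phi(x)$ be the unique point on the short flow segment through $x$ with
\[
q_i(\Phi(x))=H(q'_i(x)).
\]
Near a point of $U_i\cap U_j$ we have $q_j=h_cq_i$ and $q'_j=h'_cq'_i$ for a good path $c$, and finitely many such paths suffice. So $\Phi(x)$ does not depend on $i$ when $\F'$ is close to $\F_1$.

The map $\Phi$ is continuous, tends to the identity as $\F'$ tends to $\F_1$, and is strictly increasing along flow lines. Hence it is injective, and so it is a homeomorphism of $M_1$. It sends the level sets of $q'_i$ to those of $q_i$. Therefore it maps $\F'$ onto $\F_1$. Since $M_1$ is diffeomorphic to $M$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply formula \eqref{cut} on the arc $\{|u|>1\}$. It shows that every germ of $g$ or $\bar g$ is the germ of a circle diffeomorphism that locally belongs to $\Gamma$. Choose finitely many such diffeomorphisms that realize all these germs along $\{|u|\geq2\}$. Let $G$ be generated by them, by $P,T,A,B,S$, and by the $b_j$. The conjugates of $b_0$ by dyadic maps give (i).

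Let $f\in G$ be the identity near a point $x$. After conjugation by an element of $\langle P,A,S\rangle$, we may assume that $x\in\operatorname{int}E$ and that $f=\id$ on $[-3,3]$. Then $f$ commutes with all the $b_j$. By Lemma \ref{blender}, $f$ acts as the identity on a fixed neighborhood of $x$ in every nearby action of $G$. Thus any relation that holds near a compact set survives on that set under small perturbations.

It follows that, for a nearby action, the local pieces of $g$ and $\bar g$ fit together to maps $g'$ and $\bar g'$, and that (R1)--(R5) hold. Let $h$ be given by Theorem \ref{rigid}. Each generator of $G$ is locally a word in $P,T,A,B,S$ and the restrictions of $g,\bar g$ to $\{|u|>6\}$. Finitely many of these local expressions cover the circle, and they also survive. So $h$ conjugates every perturbed generator of $G$ to the original one, which proves (ii).
\end{proof}

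\end{document}
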